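\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\def\Mod{\mathrm{Mod}}
\def\spec{\mathrm{spec}}
\def\Im{\mathrm{Im}\,}
\def\sI{\mathcal I}
\def\sT{\mathcal T}
\def\sW{\mathcal W}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\la{\langle}
\def\ra{\rangle}

\title[Density of Torelli dilatations]{Dilatations of the Torelli group have density zero in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Farb asked for the density of the dilatations of the Torelli group in the set of all pseudo-Anosov dilatations of genus $g$, each number being counted once. We show that this density is zero for all sufficiently large $g$. More precisely, for large $T$ at most a fraction $e^{-gT/100}$ of the dilatations below $e^T$ are attained in the Torelli group. The same follows for every term of the Johnson filtration.
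\end{abstract}

\maketitle

\section{Introduction}

Write $\Mod_g$ for the mapping class group of a closed oriented surface $S_g$ of genus $g\ge2$, and $\lambda(\phi)$ for the dilatation of a pseudo-Anosov element $\phi$. The {\it Torelli group} $\sI_g$ is the kernel of the action of $\Mod_g$ on $H_1(S_g;\Z)$. It is the first term of the {\it Johnson filtration}, whose $k$th term $\sI_g(k)$ is the kernel of the outer action on the $k$-step nilpotent quotient of $\pi_1(S_g)$.

The {\it spectrum} of a subgroup $H\subset\Mod_g$ is
$$
\spec(H)=\{\log\lambda(\phi)\ :\ \phi\in H\ \mbox{is pseudo-Anosov}\}.
$$
Let $s_H(T)$ be the number of elements of $\spec(H)$ in $[0,T]$. Let $N_H(T)$ be the number of $\Mod_g$-conjugacy classes of pseudo-Anosov $\phi\in H$ with $\log\lambda(\phi)\le T$. Both numbers are finite, and $s_H\le N_H$.

\begin{question}[\cite{Farb} Question 7.12]\label{Farb-ques}
What is the density of $\spec(\sI_g(k))$ in $\spec(\Mod_g)$, for $k\ge1$?
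\end{question}

Farb also asks for the density with multiplicities, which is better understood. Eskin and Mirzakhani \cite{EM} show that $N_{\Mod_g}(T)$ has exponential growth rate $6g-6$. Hamenst\"adt \cite{Ham} shows that the homological eigenvalues of a typical class are governed by the Lyapunov exponents of the Teichm\"uller flow, so a typical class is not in $\sI_g$. These results do not answer Question~\ref{Farb-ques}. Multiplicities in the spectrum are unbounded (see \cite{Farb} \S7), so a rare family of conjugacy classes could still supply most of the numbers in it. At the bottom of the spectrum, work of Penner \cite{Pen} and of Farb, Leininger and Margalit \cite{FLM} shows that the smallest dilatations in large genus do not occur in $\sI_g$.

Our main result is the following.

\begin{theorem}\label{main-thm}
There is a $g_0$ such that, for every $g\ge g_0$ and all sufficiently large $T$,
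$$
s_{\sI_g}(T)\le e^{-gT/100}\,s_{\Mod_g}(T).
$$
\end{theorem}

\begin{corollary}
For $g\ge g_0$ and $k\ge1$, the density of $\spec(\sI_g(k))$ in $\spec(\Mod_g)$ is zero.
\end{corollary}

The proof compares two losses in the exponent $6g-6$. Restricting to the Torelli group costs an amount proportional to $g$. Put
$$
\beta_g=1+\sqrt{(6g-7)^2-g^2},
$$
so that $\beta_g<6g-6$ and $\beta_g\le\sqrt{35}\,g$.

\begin{theorem}\label{closed-thm}
For $g\ge2$ and $0\le j<3g-3$,
$$
\limsup_{T\to\infty}\frac{\log N_{\sI_g}(T)}{T}\le\max\{6g-7-j,\ \beta_g+3j\}.
$$
In particular, taking $j=\lfloor g/50\rfloor$, the left side is at most $5.98\,g$.
\end{theorem}

Forgetting multiplicities costs only $o(g)$.

\begin{proposition}\label{distinct-prop}
For each $k\ge2$ there is a constant $C_k$ such that, for all large $g$,
$$
\liminf_{T\to\infty}\frac{\log s_{\Mod_g}(T)}{T}\ge\frac{6k-6}{k+2}\,g-C_k.
$$
\end{proposition}

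Theorem~\ref{main-thm} follows on choosing $k$ with $(6k-6)/(k+2)>5.995$. We have not computed $g_0$, and the argument leaves small genus open.

\begin{question}
Does $\spec(\sI_g)$ have density zero for every $g\ge2$?
\end{question}

For Theorem~\ref{closed-thm} we use the determinant of the imaginary part of the period matrix as a positive supersolution. Its Laplacian along Teichm\"uller discs is the basis of the Kontsevich--Forni formula \cite{Forni}. We take the trace over all directions, using Miyachi's formula for the Levi form of extremal length \cite{Miy}. The link between positive supersolutions and orbit growth is familiar from Sullivan's work \cite{Sul}.

For Proposition~\ref{distinct-prop} we take fibers of large genus in mapping tori of a fixed surface. Specializing a Teichm\"uller polynomial to obtain dilatations in large genus is a technique of McMullen \cite{McM}, and Hironaka \cite{Hir} used it to treat all genera at once. In our family the dilatation recovers the leading factor of the polynomial, and that factor nearly recovers the mapping class.

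Section~\ref{background-sec} collects the results we quote. Theorem~\ref{closed-thm} is proved in Sections~\ref{orbit-sec} and~\ref{closed-sec}, and Proposition~\ref{distinct-prop} in Section~\ref{cone-sec}.

\section{Background and tools}\label{background-sec}

A {\it curve} is an essential simple closed curve up to isotopy, and $T_a$ is the Dehn twist about $a$. The letter $C$ stands for constants that may change from line to line. On a fixed closed hyperbolic surface, $i(a,b)\le C\ell(a)\ell(b)$, and $\ell(a)\le C\,i(a,\nu)$ for a fixed filling family $\nu$. If the curves $c_l$ are disjoint, the $N_l$ have one sign, and $U=\prod T_{c_l}^{N_l}$, then
\begin{equation}\label{twist-eqn}
\Big|\,i(Ua,b)-\sum_l|N_l|\,i(a,c_l)\,i(c_l,b)\Big|\le i(a,b)
\end{equation}
(see \cite{FM} Proposition 3.4).

\begin{theorem}[Fathi \cite{Fathi}]\label{Fathi-thm}
If the orbit of a curve $e$ under a mapping class $f$ fills, then $fT_e^N$ is pseudo-Anosov for all but at most seven integers $N$.
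\end{theorem}

\begin{theorem}[Eskin--Mirzakhani \cite{EM}]\label{EM-thm}
Given $\epsilon>0$ there are $\delta,C>0$ with the following property. For $j\ge1$, at most $Ce^{(6g-6-j+\epsilon)T}$ closed Teichm\"uller geodesics of length at most $T$ stay in the part of moduli space where at least $j$ curves have hyperbolic length at most $\delta$.
\end{theorem}

Let $\sT$ be Teichm\"uller space, of complex dimension $n=3g-3$. A quadratic differential $\psi$ is a cotangent vector, paired with a Beltrami differential $\mu$ by $\int\mu\psi$. For a nonzero measured foliation $\xi$ and $X\in\sT$, let $q$ be the quadratic differential on $X$ with horizontal foliation $\xi$ \cite{HM}. The {\it extremal length} $E_\xi(X)=\int|q|$ is continuous in $(\xi,X)$. It satisfies $i(\xi,\xi')^2\le E_\xi E_{\xi'}$, Gardiner's formula $\partial E_\xi=q$, and the Dirichlet principle
\begin{equation}\label{Dirichlet-eqn}
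E_\xi(X_\mu)\le\int_X\frac{\big|1+\mu q/|q|\big|^2}{1-|\mu|^2}\,|q|
\end{equation}
(see \cite{Gar,GM}). Both $E_\xi$ and $\log E_\xi$ are plurisubharmonic \cite{LS,Miy}. A $K$-quasiconformal map changes extremal and hyperbolic lengths by a factor of at most $K$.

We next fix notation for cyclic covers. Let $S$ be a closed surface, let $x\in H^1(S;\Z)$ be primitive, and let $\widetilde S$ be the corresponding infinite cyclic cover, with deck generator $\sigma$. Fix a continuous {\it height} function on $\widetilde S$ that $\sigma$ increases by $1$. A curve in $S$ is {\it level} if $x$ vanishes on it. We use the same letter for a level curve and a chosen lift, and put
$$
\la a,b\ra(t)=\sum_{j\in\Z}i(a,\sigma^jb)\,t^j.
$$
The value at $t=1$ is the intersection number in $S$. For a level curve $c$, we lift $T_c$ to the product of the twists about all lifts of $c$. Then (\ref{twist-eqn}) gives, coefficient by coefficient,
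\begin{equation}\label{poly-eqn}
\big|\la T_c^Na,b\ra-|N|\la a,c\ra\la c,b\ra\big|\le\la a,b\ra.
\end{equation}

We use the theory of Fried and McMullen in the following form.

\begin{proposition}[\cite{Fried1,Fried2,McM}]\label{cone-prop}
Let $f$ be a homeomorphism of $S$ that fixes $x$ and represents a pseudo-Anosov class. Suppose that a lift $\tilde f$ changes heights by at most $K$. For a level curve $a$ and $t>0$, the limit
$$
\rho(t)=\lim_{p\to\infty}\la\tilde f^pa,a\ra(t)^{1/p}
$$
exists and is real analytic in $t$. Moreover:
\begin{enumerate}
\item $\Theta(t,\rho(t))=0$ for some $\Theta\in\Z[t^{\pm1},u]$ that is monic in $u$ and has exponents bounded in terms of $K$ and the genus of $S$.
\item For each integer $m>K$, the function $\rho(t)/t^m$ is strictly decreasing. The solution of $\rho(\lambda)=\lambda^m$ is the dilatation of a pseudo-Anosov map of the closed surface $\widetilde S/\la\sigma^m\tilde f^{-1}\ra$.
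\end{enumerate}
\end{proposition}

\begin{proof}
Lift a Markov partition of the pseudo-Anosov representative, with size bounded in terms of the genus. Its transition matrix $P(t)$ gives weight $t^j$ to a transition that climbs $j$ levels. The flat geodesic of $a$ is a finite union of segments transverse to both foliations. Hence $\la\tilde f^pa,a\ra(t)$ is comparable to $\|P(t)^p\|$ for large $p$, and $\rho(t)$ is the Perron--Frobenius eigenvalue of $P(t)$.

The exponents in $\la\tilde f^pa,a\ra$ have absolute value at most $pK+O(1)$. Thus $\rho(t)/t^K$ is non-increasing, and a cycle of length $p$ and weight $t^j$ has $|j|\le pK$. This gives (1), with $\Theta=\det(u-P(t))$.

The mapping torus has a primitive cohomology class taking the value $mp-j\ge(m-K)p$ on the closed orbit given by such a cycle. By \cite{Fried1} it is dual to a cross-section of the suspension flow. This section is the quotient in (2), since $\widetilde S$ is the orbit space of the flow in the associated $\Z^2$-cover. The equation for its dilatation is the specialization formula of \cite{Fried2,McM}.
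\end{proof}

\section{Orbits of the stabilizer of a Lagrangian}\label{orbit-sec}

Fix a pants decomposition $P=\{\gamma_1,\dots,\gamma_n\}$. Its curves span a Lagrangian summand of $H_1(S_g;\Z)$. Let $G\subset\Mod_g$ be the stabilizer of this summand. It contains $\sI_g$ and the group $\Z^P$ of twists about $P$. Let $\Pi$ be the period matrix in a symplectic basis whose $a$-cycles span the summand. Then
$$
F=(\det\Im\Pi)^{1/2}
$$
is a smooth, positive, $G$-invariant function on $\sT$.

When $q$ has simple zeros, put $\|\psi\|_q^2=\int|\psi|^2/|q|$ on the cotangent space, and use the same symbol for the dual norm. The Levi form below is due to Miyachi \cite{Miy}. We recall the computation because we also need the volume form.

\begin{proposition}\label{Levi-prop}
The function $E_\xi$ is locally $C^{1,1}$. Where $q$ has simple zeros, its Levi form is $2\|\cdot\|_q^2$, and $V_\xi=(dd^cE_\xi)^n$ is a constant multiple of Lebesgue measure in the real parts of the periods of $\sqrt q$.
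\end{proposition}

\begin{proof}
By (\ref{Dirichlet-eqn}), $E_\xi$ is locally semiconcave. Being also subharmonic, it is locally $C^{1,1}$.

On the orienting double cover write $[\sqrt q]=y+iy'$. The class $y'$ is fixed by $\xi$, and the anti-invariant class $y$ serves as a local coordinate. If $v$ is the variation of $y$ in the direction $\mu$, then $v^{0,1}$ is the harmonic part of $\mu\sqrt q$. So the complex structure of $\sT$ becomes the Hodge star, up to sign. Pairing with the forms $\psi/\sqrt q$ shows that the Hodge norm of $v$ is a constant multiple of $\|\mu\|_q$.

We have $E_\xi=\frac12\int y\wedge y'$ and $y'=*y$, so $dE_\xi(*v)=\frac12\int v\wedge y$. Therefore $dd^cE_\xi$ is a constant multiple of the intersection form. This gives the volume form, and the Levi form up to a constant. The constant is $2$, because $E_\xi$ is multiplied by $|1+s|^2/(1-|s|^2)$ on the disc $\mu=s\bar q/|q|$.
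\end{proof}

Now take $\xi=P$, and write $E=E_P$ and $V=V_P$. These descend, along with $F$, to $W=\sT/\Z^P$. The differential $q$ has $n$ cylinders of height $1$, with circumferences $c_i>0$ and twists $t_i\in\R/c_i\Z$. These are coordinates on $W$, and $E=\sum c_i$. The zeros are simple unless one cuff of a pair of pants is as long as the other two together. The exceptions form a null set, as they are covered by analytic images of cells of lower dimension. Off this set $dV\asymp\prod dc_i\,dt_i$.

Let $\Delta$ be the trace of the Levi form with respect to $\|\cdot\|_q$. Then $\Delta f\,dV$ is a constant multiple of $dd^cf\wedge(dd^cE)^{n-1}$. The form $(dd^cE)^{n-1}$ is closed and locally bounded, so
\begin{equation}\label{parts-eqn}
\int_WF\,\Delta f\,dV=\int_Wf\,\Delta F\,dV
\end{equation}
for compactly supported $f$ of class $C^{1,1}$.

\begin{proposition}\label{super-prop}
Almost everywhere,
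$$
\Delta E=2n,\qquad\|\partial E\|_q^2=E,\qquad\Delta F\le-\frac{g^2}{4E}\,F.
$$
\end{proposition}

\begin{proof}
The equalities follow from Proposition~\ref{Levi-prop} and $\partial E=q$. Let $u=-\log\det\Im\Pi$. At a given point, make a constant real change of basis so that $\Im\Pi$ is the identity. The normalized abelian differentials $\omega_1,\dots,\omega_g$ are then orthonormal, and Rauch's formula reads $\partial\,\Im\Pi_{ij}=\pm\omega_i\omega_j$. Thus $\partial u=\mp\sum\omega_i^2$, and the Levi form of $u$ is $\sum_{i,j}|\int\mu\,\omega_i\omega_j|^2$. Put $B=\sum|\omega_i|^2$. By the Cauchy--Schwarz inequality,
$$
\Delta u=\int\frac{B^2}{|q|}\ge\frac{(\int B)^2}{\int|q|}=\frac{g^2}{E}.
$$
Also $\|\partial u\|_q^2\le\Delta u$, since $|\sum\omega_i^2|\le B$. As $F=e^{-u/2}$, we obtain $\Delta F\le-\frac14F\Delta u$.
\end{proof}

\begin{proposition}\label{mass-prop}
For $R\ge1$ we have $\int_{\{E\le R\}\subset W}F\,dV\le CR^{\,n+\beta_g/2}$.
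\end{proposition}

\begin{proof}
We first check that the integral is finite for each $R$. On $\{E\le R\}$ we have $c_i^2/R\le E_{\gamma_i}\le R$. So the hyperbolic lengths $\ell_i$ of the $\gamma_i$ are bounded above, and $\ell_i^{-1}\le Cc_i^{-2}$ \cite{Mas}. The quadratic form $\Im\Pi$ gives the least energy of a closed real $1$-form with prescribed $a$-periods. If the resulting period on $\gamma_i$ is $p_i$, use $p_i$ times the angular form on the collar of $\gamma_i$. Extend it over the complement of the collars, which has bounded geometry. The energy is at most $C\sum p_i^2/\ell_i$. By the Cauchy--Binet formula $F^2\le C\prod\ell_i^{-1}$. Hence $F\le C\prod c_i^{-1}$, which is integrable because $t_i$ ranges over a circle of length $c_i$.

The function $\tau=\sum\log E_{\gamma_i}$ is plurisubharmonic. The inner product of $\partial\tau$ with $\partial E=q$ has absolute value at most $\int|\partial\tau|\le n$. Choose a smooth convex non-decreasing $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi(0)=1$. For a non-negative $\theta\in C_c^\infty(0,\infty)$, the function $f=\theta(E)\chi(\tau/k)$ has compact support in $W$. Apply (\ref{parts-eqn}) and expand $\Delta f$. The term containing $\Delta\chi(\tau/k)$ is non-negative, and the cross term integrates to $O(1/k)$. Letting $k\to\infty$ and using Proposition~\ref{super-prop} gives
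$$
\int_W\Big(E\theta''(E)+2n\theta'(E)+\frac{g^2}{4E}\theta(E)\Big)F\,dV\le0.
$$
Write the push-forward of $F\,dV$ under $r=\log E$ as $e^{(n+1/2)r}z(r)\,dr$, where $z$ is a non-negative distribution. The inequality says that $z''\le\kappa^2z$, with $4\kappa^2=(2n-1)^2-g^2$. It follows that $z$ is a continuous function and that $z(r)\le Ce^{\kappa r}$ for $r\ge0$. Finally, $\frac12+\kappa=\beta_g/2$.
\end{proof}

Complete $P$ to a {\it marking} $\mathbf m$ by adding, for each $\gamma\in P$, a curve $\gamma^*$ that crosses $\gamma$ minimally and misses the rest of $P$. Put $\|\phi\|=i(\mathbf m,\phi\mathbf m)$.

\begin{proposition}\label{orbit-prop}
At most $CL^{\beta_g}$ elements $\phi\in G$ have $\|\phi\|\le L$.
\end{proposition}

\begin{proof}
Fix $X_0\in\sT$ and a small open ball $D$ about it. For any $\xi$, the map sending $X$ to the vertical foliation of $q$ is continuous and injective, hence open. Foliations with only three-pronged singularities and no saddle connections are dense. So $q$ has simple zeros somewhere in $D$, and $V_\xi(D)>0$. The measure $V_\xi$ is weakly continuous in $\xi$ \cite{BT}, so $V_\xi(D)$ is lower semicontinuous. Compactness of the space of projective foliations now gives
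$$
V_\xi(D)\ge E_\xi(X_0)^n/C.
$$

Consider the cosets $\phi\Z^P\subset G$ with $R/2<E_{\phi P}(X_0)\le R$. The balls $\phi^{-1}D$ map to $\{E\le CR\}\subset W$ with bounded overlap. Each has volume at least $R^n/C$, and $F\ge1/C$ on each. By Proposition~\ref{mass-prop} there are at most $CR^{\beta_g/2}$ such cosets. Since $E_\xi(X_0)\asymp i(\mathbf m,\xi)^2$, the elements with $\|\phi\|\le L$ lie in at most $CL^{\beta_g}$ cosets.

Choose $\psi\in\sI_g$, a high power of a pseudo-Anosov element, such that every pair $\gamma_i,\psi\gamma_j$ fills. Then
$$
\|\phi\|\le C\big(i(\mathbf m,\phi\gamma_i)+i(\mathbf m,\phi\psi\gamma_j)\big)\qquad\mbox{for all $i,j$.}
$$
Replacing $\phi$ by $\phi\psi$ where necessary, it suffices to count elements with $\|\phi\|\asymp L$ and $i(\mathbf m,\phi\gamma_i)\ge L/C$ for all $i$, and then to sum over dyadic scales. If $\phi$ and $\phi'=\phi\prod T_{\gamma_i}^{N_i}$ are two such elements, then (\ref{twist-eqn}) gives
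$$
|N_i|\,i(\mathbf m,\phi\gamma_i)\le i(\mathbf m,\phi\gamma_i^*)+i(\mathbf m,\phi'\gamma_i^*)\le CL.
$$
So each coset contains boundedly many of them.
\end{proof}

\section{Closed geodesics with monodromy in the Torelli group}\label{closed-sec}

Proposition~\ref{orbit-prop} does not directly count conjugacy classes, because an axis may avoid the thick part of $\sT$. We deal with this by removing the twisting about short curves. Given $A\subset P$, let $\mathbf m_A$ be $\mathbf m$ with the curves $\gamma^*$, $\gamma\in A$, deleted.

\begin{lemma}\label{untwist-lem}
Let $\nu$ be a subset of a mapping class image of $\mathbf m$. There is a product $U=\prod_{\gamma\in A}T_\gamma^{a_\gamma}$ with
$$
i(U\mathbf m,\nu)\le C\big(i(\mathbf m_A,\nu)+1\big).
$$
Here $|a_\gamma|\le i(\gamma^*,z)+C$ for every $z\in\nu$ that crosses $\gamma$, and $a_\gamma=0$ if there is no such $z$.
\end{lemma}

\begin{proof}
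Let $(m_\gamma,t_\gamma)$ be Dehn--Thurston coordinates. We use two standard estimates (see \cite{Min}). First,
$$
i(T_\gamma^a\gamma^*,z)\le C\big(|t_\gamma(z)-a\,m_\gamma(z)|+i(P,z)\big).
$$
Second, the ratios $t_\gamma/m_\gamma$ of two curves $z,z'$ crossing $\gamma$ differ by at most $i(z,z')+C$. The curves of $\nu$ have bounded mutual intersection. So we may take $a_\gamma$ to be the integer part of this ratio for any one of them that crosses $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed-thm}]
Fix $\epsilon>0$, take a small $\delta$ as in Theorem~\ref{EM-thm}, and let $L=e^T$. Call a curve {\it short} if its length is at most $\delta$. Classes whose axes always have more than $j$ short curves have growth rate at most $6g-7-j+\epsilon$. It remains to count the classes of $\phi\in\sI_g$ with $\lambda(\phi)\le L$ whose axis contains a point $X$ with at most $j$ short curves.

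Extend the set $A$ of short curves on $X$ to a pants decomposition $P$ of bounded length. Choose each $\gamma^*$ as short as possible, so that $E_{\gamma^*}(X)\le C/\ell_X(\gamma)$ \cite{Min}. After conjugating $\phi$, the pair $(\mathbf m,A)$ belongs to a fixed finite list. The curves of $\mathbf m_A$ have bounded extremal length on $X$. For any curves $a,b$,
\begin{equation}\label{cross-eqn}
i(a,\phi b)\le L\sqrt{E_a(X)E_b(X)}.
\end{equation}

Since $\phi$ has no periodic curve, $A$ is partitioned into maximal {\it chains} $\gamma,\phi\gamma,\dots,\phi^{k-1}\gamma$. The curve $\phi^k\gamma$ is not short, and $\phi$ changes lengths by a factor of at most $L^2$. So every $\gamma$ in a chain of size $k$ satisfies $E_{\gamma^*}(X)\le CL^{2k}$.

Apply Lemma~\ref{untwist-lem} to $\nu=\phi\mathbf m_A$. By (\ref{cross-eqn}) we obtain $U=\prod T_\gamma^{a_\gamma}$ with $i(U\mathbf m,\phi\mathbf m_A)\le CL$, and with $|a_\gamma|\le CL^{k+1}$ on a chain of size $k$. Apply it again to $\nu=\phi^{-1}U\mathbf m$, obtaining $U'=\prod T_\gamma^{b_\gamma}$. Then
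$$
\phi'=U^{-1}\phi U'\in G\qquad\mbox{and}\qquad\|\phi'\|\le CL.
$$

We bound $b_\gamma$ for $\gamma$ in a chain of size $k$. If $\phi\gamma\notin A$, then $\phi\gamma$ crosses a curve of $\mathbf m_A=U\mathbf m_A$, and so $|b_\gamma|\le CL^{k+1}$. If $\phi\gamma\in A$, use $z=\phi^{-1}U(\phi\gamma)^*$ to get
$$
|b_\gamma|\le i\big(\phi(\gamma^*),(\phi\gamma)^*\big)+4|a_{\phi\gamma}|+C\le CL^{2k+1}.
$$

Now $\phi$ is conjugate to $\phi'\prod T_\gamma^{a_\gamma-b_\gamma}$. The map $\phi'$ sends each curve of a chain, except the last, to the next one. Conjugation by twists therefore moves exponents freely along a chain. Hence the conjugacy class of $\phi$ is determined by $\phi'$, the chains, and the sum of the exponents on each chain. For a chain of size $k$ this sum has at most $CL^{3k}$ possible values. The sizes add up to at most $j$, so Proposition~\ref{orbit-prop} leaves at most $CL^{\beta_g+3j}$ classes.
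\end{proof}

\section{Distinct dilatations from fibered cones}\label{cone-sec}

Fix $k\ge2$. Let $S=Y\cup Z$ be a closed hyperbolic surface, where $Y$ and $Z$ have genus $k$ and $3$ and share one geodesic boundary curve. Curves ``in $Y$'' or ``in $Z$'' are understood to be non-peripheral. Let $c$ be a curve meeting each of $Y$ and $Z$ in one non-separating arc. Let $x\in H^1(S;\Z)$ vanish on $Y$ and be dual on $Z$ to the arc $c\cap Z$. Then $c$ is level, and its lift meets exactly one lift $Y_0$ of $Y$. Curves in $Y$ are lifted to $Y_0$. A homeomorphism supported in $Y$ is lifted so as to be the identity on the preimage $\widetilde Z$ of $Z$.

\begin{lemma}\label{blocks-lem}
For large $L$ there is a set $\sW_L$ of homeomorphisms supported in $Y$, with $\#\sW_L\asymp L^{6k-4}$, such that the curves $wc$, $w\in\sW_L$, are distinct, $\ell(wc)\ge L/C$, and $\ell(wa)\le CL\,\ell(a)$ for every curve $a$.
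\end{lemma}

\begin{proof}
The number of non-separating curves $d$ in $Y$ with $L/2\le\ell(d)\le L$ is comparable to $L^{6k-4}$ \cite{Mir}. Pull $d$ to $\partial Y$ along a shortest segment. This gives a non-separating arc of length $O(L)$, which we may take to have the same endpoints as $c\cap Y$. The arc determines $d$ up to two choices, and it crosses each curve in $Y$ at least as often as $d$ does.

Fix arcs that cut $Y$ into a disc. Our arc divides them into pieces of bounded length, and boundedly many of these pieces suffice to cut its complement into discs. Together with the arc and $\partial Y$, they form a filling graph of length $O(L)$, of one of finitely many topological types. For each type fix a model in which the arc is $c\cap Y$, and let $w$ carry the model to the graph. Any curve $a$ can be homotoped to cross $Y$ along $O(\ell(a))$ edges of the model, which gives the last estimate.
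\end{proof}

\begin{lemma}\label{long-lem}
Suppose that $a$ and $\partial Y$ fill $S$. Then there are separating curves $e$ in $Z$ such that $a$ and $e$ fill $S$ and a lift of $e$ spans an arbitrarily long interval of heights.
\end{lemma}

\begin{proof}
Since $a$ cuts $Z$ into discs, only finitely many classes of essential arcs in $Z$ miss $a$, and every curve missing $a$ contains one of them. A filling measured lamination of $Z$ crosses all these arcs. Choose one close to a curve on which $x\ne0$, so that some leaf climbs as far as we wish. Both properties pass to nearby curves, and separating curves are dense among the projective laminations of $Z$.
\end{proof}

We also record an elementary fact. Let $a$ be a level curve whose lifts cut $\widetilde Z$ into pieces of bounded diameter. Examples are $c$, and any level curve that fills together with $\partial Y$. If the heights on a closed geodesic $e\subset\widetilde Z$ range from $O(1)$ to $K$, with $K$ large, then
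\begin{equation}\label{span-eqn}
\mbox{the extreme exponents of $\la e,a\ra$ are $O(1)$ and $K+O(1)$.}
\end{equation}
The constants do not depend on $e$.

Call a level curve $\alpha$ {\it admissible} if $\alpha$ and $\partial Y$ fill $S$, and $\la d,\alpha\ra$ has at least two terms for every curve $d$ in $Y$. Such curves exist. Take a separating curve $a$ that fills together with $\partial Y$, a curve $e$ from Lemma~\ref{long-lem}, and $\alpha=T_a^Me$ with $M$ large. Then $\la d,\alpha\ra=M\la d,a\ra\la a,e\ra$ has at least two terms by (\ref{span-eqn}). By (\ref{twist-eqn}), $\alpha$ also crosses $\partial Y$ and every curve in $Z$.

\begin{proposition}\label{read-prop}
There is a finite set of admissible curves with the following property. For each large $L$, it contains an $\alpha$ for which $\la wc,\alpha\ra$ takes at least $L^{6k-6}$ values on $\sW_L$.
\end{proposition}

\begin{proof}
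Write $\zeta=wc$. Let $\alpha$ be admissible and let $d$ be a curve in $Y$. If $z$ is $\zeta$ or a curve in $Y$, then $\la z,d\ra$ is a constant, so (\ref{poly-eqn}) gives
\begin{equation}\label{step-eqn}
\la z,T_\alpha d\ra=\la z,\alpha\ra\la\alpha,d\ra+\mbox{a constant.}
\end{equation}
For $z$ in $Y$ the product has at least three terms, so the left side has at least two. By (\ref{twist-eqn}), $T_\alpha d$ crosses $\partial Y$ and every curve in $Z$. Thus $T_\alpha d$ is admissible. Since $\la\alpha,d\ra$ is not a unit of $\Q[t^{\pm1}]$, equation (\ref{step-eqn}) also shows that $\la\zeta,T_\alpha d\ra$ determines $\la\zeta,\alpha\ra$.

The curve $\eta=T_\alpha^{-1}\zeta$ has length $O(L)$ and lies in a compact subsurface of $\widetilde S$ that depends only on $\alpha$. Use Dehn--Thurston coordinates there, with $\partial Y_0$ as a pants curve. All coordinates except the twist about $\partial Y_0$ are determined by intersection numbers with finitely many curves that do not cross $\partial Y_0$ (see \cite{FLP}). Let $d_1,\dots,d_r$ be those in $Y_0$. They can be chosen independently of $\alpha$.

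The number $i(\eta,d_p)$ is the constant term of $\la\zeta,T_\alpha d_p\ra$. For each remaining curve $z$, including $\partial Y_0$, we have $i(\zeta,z)=i(c,z)$. So (\ref{twist-eqn}) shows that $\la\zeta,\alpha\ra$ determines $i(\eta,z)$ up to a bounded error. The missing twist has $O(L)$ values. Therefore the $r$ polynomials $\la\zeta,T_\alpha d_p\ra$ together leave $O(L)$ possibilities for $\zeta$.

Choose $w\in\sW_L$ uniformly at random, let $H$ denote Shannon entropy, and put $h(\alpha)=H(\zeta\mid\la\zeta,\alpha\ra)-\log L$. By subadditivity, what we have shown gives
$$
h(\alpha)\le\sum_{p=1}^r\big(h(\alpha)-h(T_\alpha d_p)\big)+O_\alpha(1).
$$
So $h(T_\alpha d_p)\le(1-1/r)h(\alpha)+O_\alpha(1)$ for some $p$. Start from a fixed admissible curve. After a number of such steps depending only on $k$, we reach an $\alpha$ with $h(\alpha)\le\frac12\log L$. Only finitely many curves can be reached in this way. The entropy of $\la\zeta,\alpha\ra$ is then at least $(6k-\frac{11}2)\log L-O(1)$, which proves the claim.
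\end{proof}

Fix a bounding pair map $b$ in $Z$ whose curves cut off a subsurface of genus one and have $x=\pm1$. Lift it so that it is the identity on $Y_0$. Its powers will adjust the genus of the fiber.

\begin{proposition}\label{decode-prop}
Let $\alpha$ be admissible and let $0\le r\le k+1$. There are a separating curve $e$ in $Z$ and positive integers $M,N_0,K_1,C$ with the following properties. For large $L$, for $w\in\sW_L$, and for $N$ a positive multiple of $N_0$, put
$$
f=T_\alpha^M\,w\,T_c\,b^r\,T_e^N.
$$
\begin{enumerate}
\item The lift of $f$ changes heights by at most $K_1$. For each $w$, the map $f$ is pseudo-Anosov for all but at most seven $N$.
\item For $t\ge1$, the function $\rho$ of Proposition~\ref{cone-prop} satisfies $\rho(t)\le CNLt^{K_1}$, and it is strictly increasing in $N$.
\item The function $\rho$ and the number $N$ together leave at most $C$ possibilities for $\la wc,\alpha\ra$.
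\end{enumerate}
\end{proposition}

\begin{proof}
Write $f_0=T_\alpha^MwT_cb^r$ and $\zeta=wc$, and use the same letters for the lifts. Take $e$ from Lemma~\ref{long-lem}, applied to $\alpha$, with the least height of its lift in $[0,1)$ and greatest height $K$. Put
$$
R=M\la b^re,c\ra\la\alpha,e\ra.
$$
There is an integer $D$, independent of $w$, $M$ and $e$, such that $f_0$ changes heights by at most $D$, the exponents of $\la\zeta,\alpha\ra$ lie in $[-D,D]$, and $\deg R\ge K-D$. The last assertion is (\ref{span-eqn}) for $b^{-r}c$ and $\alpha$. Fix $e$ with $K>6D$, and take $K_1\ge K+D+1$. From now on constants may depend on $e$.

Since $w$ fixes curves in $Z$, we have $f_0e=T_\alpha^M\eta$ with $\eta=T_\zeta b^re$. For the same reason $\la\eta,e\ra$ and $\la b^re,\zeta\ra=\la b^re,c\ra$ do not depend on $w$. As $\alpha$ and $\partial Y$ fill, $i(\zeta,\alpha)\ge L/C$, and so $i(\eta,\alpha)\ge1$ for large $L$. If a curve $z$ misses both $e$ and $f_0e$, then (\ref{twist-eqn}) and the fact that $\alpha$ and $e$ fill give
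$$
M\,i(\eta,\alpha)\,i(\alpha,z)\le i(\eta,z)\le C\big(i(\eta,\alpha)+i(\eta,e)\big)\,i(\alpha,z),
$$
with $i(\alpha,z)>0$. Fix $M$ so large that this is impossible. Then $e$ and $f_0e$ fill, and Theorem~\ref{Fathi-thm} gives (1).

Put $I_s=\la f_0^se,e\ra$ for $s\ge1$. Two applications of (\ref{poly-eqn}) give
\begin{equation}\label{I-eqn}
I_1=R\,\la\zeta,\alpha\ra+O(1)
\end{equation}
coefficient by coefficient. The polynomial $I_s$ has non-negative coefficients and degree at most $K+sD$, and $I_s(1)\le(CL)^s$ by Lemma~\ref{blocks-lem}. So there is a constant $C_1$ such that, for all $t\ge1$,
$$
I_1\ge Lt^{K-2D}/C_1\qquad\mbox{and}\qquad I_s\le t^KB^s,\quad\mbox{where }B=C_1Lt^D.
$$
Put $Q=t^KB/I_1\ge1$ and fix $N_0>8C_1^4$. Since $K>6D$,
\begin{equation}\label{error-eqn}
4QB\le4C_1^3Lt^{4D}<\tfrac12N_0I_1.
\end{equation}

Let $y_{p,s}=\la f_0^sf^pe,e\ra(t)$. By (\ref{poly-eqn}),
$$
|y_{p+1,s}-Ny_{p,0}I_{s+1}|\le y_{p,s+1}.
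$$
We claim that $y_{p,s}\le4QB^sy_{p,0}$ for all $p\ge1$ and $s\ge0$. This holds for $p=1$, where $y_{1,s}=I_{s+1}$. If it holds for $p$, then
$$
|y_{p+1,0}-NI_1y_{p,0}|\le4QB\,y_{p,0},\qquad y_{p+1,s}\le QB^s(NI_1+4B)\,y_{p,0}.
$$
With (\ref{error-eqn}), these give $y_{p+1,s}\le3QB^sy_{p+1,0}$, which proves the claim. The first of the two inequalities now yields
$$
|\rho(t)-NI_1(t)|\le4QB\qquad(t\ge1).
$$
This and (\ref{error-eqn}) prove (2). They also show that $\rho-NI_1=O(t^{4D})$ as $t\to\infty$. Hence $\rho$ and $N$ determine the coefficients of $I_1$ in all degrees above $4D$, and in particular in degrees $\deg R-D,\dots,\deg R+D$. In those degrees (\ref{I-eqn}) is a fixed invertible triangular system for the coefficients of $\la\zeta,\alpha\ra$, with bounded errors. This proves (3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{distinct-prop}]
Only finitely many pairs $(\alpha,r)$ arise from Proposition~\ref{read-prop}, so we may take $K_1$, $N_0$ and $C$ to depend only on $k$. Write a large $g$ as
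$$
g=1+m(k+2)+r,\qquad0\le r\le k+1.
$$

We first compute the genus of the fiber in Proposition~\ref{cone-prop}. The {\it flux} of an end-preserving homeomorphism of $\widetilde S$ is the signed genus between a curve separating the two ends and its image. It is a homomorphism to $\Z$ (see \cite{APV}). The flux of $\sigma$ is $k+2$. The lifts of $w$ and of twists about level curves have flux $0$, since on any compact set they agree with compactly supported maps. The lift of $b$ shifts the preimage of a subsurface of Euler characteristic $-2$ by one level. So it has flux $\pm1$, and after inverting $b$ if necessary the flux is $-1$. Thus $\sigma^m\tilde f^{-1}$ has flux $g-1$, and its quotient has genus $g$. Each pseudo-Anosov $f$ therefore gives a dilatation $\lambda=\lambda(w,N)$ in genus $g$, with $\lambda^m=\rho(\lambda)$.

Next, there is a $d_0$, independent of $m$, such that $\lambda$ determines $\rho$ up to $C$ choices whenever its algebraic degree exceeds $d_0$. Indeed, $\rho$ is analytic, so it satisfies one irreducible factor of $\Theta$. If two maps give the same $\lambda$, their factors both vanish at $(\lambda,\lambda^m)$. Either the factors coincide, or their resultant in $u$ is a nonzero Laurent polynomial with bounded exponents that vanishes at $\lambda$. Finally, each factor has boundedly many analytic branches.

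Let $\Lambda=e^T$ be large and put $d_1=d_0^2+1$. A dilatation is an algebraic integer that dominates its conjugates. So at most $\Lambda^{d_1}$ dilatations up to $\Lambda$ have degree at most $d_0$. For $m>K_1+d_1+1$ put
$$
L=\Lambda^{m-K_1-d_1-1},
$$
choose $\alpha$ by Proposition~\ref{read-prop}, and let $N$ run over the first $\lceil\Lambda^{d_1}\rceil+8$ positive multiples of $N_0$. By Proposition~\ref{decode-prop}(2), $\lambda^{m-K_1}\le CNL$, so $\lambda\le\Lambda$. Also, for fixed $w$, different $N$ give different $\lambda$. Hence for each $w$ we can choose $N$ so that $f$ is pseudo-Anosov and $\lambda(w,N)$ has degree greater than $d_0$.

For these choices the pair $(\lambda,N)$ leaves boundedly many possibilities for $\la wc,\alpha\ra$, by Proposition~\ref{decode-prop}(3). Proposition~\ref{read-prop} now gives
$$
s_{\Mod_g}(T)\ge L^{6k-6}\Lambda^{-d_1}/C.
$$
The exponential growth rate is therefore at least $(6k-6)(m-K_1-d_1-1)-d_1$. Since $m=g/(k+2)+O(1)$, the proof is complete.
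\end{proof}

\begin{thebibliography}{99}

\bibitem{APV} J. Aramayona, P. Patel and N. Vlamis, The first integral cohomology of pure mapping class groups, {\it Int. Math. Res. Not.} (2020).

\bibitem{BT} E. Bedford and B. A. Taylor, The Dirichlet problem for a complex Monge--Amp\`ere equation, {\it Invent. Math.} 37 (1976).

\bibitem{EM} A. Eskin and M. Mirzakhani, Counting closed geodesics in moduli space, {\it J. Mod. Dyn.} 5 (2011).

\bibitem{Farb} B. Farb, Some problems on mapping class groups and moduli space, {\it Proc. Sympos. Pure Math.} 74 (2006); arXiv:math/0606432.

\bibitem{FLM} B. Farb, C. Leininger and D. Margalit, The lower central series and pseudo-Anosov dilatations, {\it Amer. J. Math.} 130 (2008).

\bibitem{FM} B. Farb and D. Margalit, {\it A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Fathi} A. Fathi, Dehn twists and pseudo-Anosov diffeomorphisms, {\it Invent. Math.} 87 (1987).

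\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, {\it Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem{Forni} G. Forni, Deviation of ergodic averages for area-preserving flows on surfaces of higher genus, {\it Ann. of Math.} 155 (2002).

\bibitem{Fried1} D. Fried, The geometry of cross sections to flows, {\it Topology} 21 (1982).

\bibitem{Fried2} D. Fried, Flow equivalence, hyperbolic systems and a new zeta function for flows, {\it Comment. Math. Helv.} 57 (1982).

\bibitem{Gar} F. Gardiner, Measured foliations and the minimal norm property for quadratic differentials, {\it Acta Math.} 152 (1984).

\bibitem{GM} F. Gardiner and H. Masur, Extremal length geometry of Teichm\"uller space, {\it Complex Variables Theory Appl.} 16 (1991).

\bibitem{Ham} U. Hamenst\"adt, Typical properties of periodic Teichm\"uller geodesics: Lyapunov exponents, {\it Ergodic Theory Dynam. Systems} 43 (2023).

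\bibitem{Hir} E. Hironaka, Small dilatation mapping classes coming from the simplest hyperbolic braid, {\it Algebr. Geom. Topol.} 10 (2010).

\bibitem{HM} J. Hubbard and H. Masur, Quadratic differentials and foliations, {\it Acta Math.} 142 (1979).

\bibitem{LS} L. Liu and W. Su, Variation of extremal length functions on Teichm\"uller space, {\it Int. Math. Res. Not.} (2017).

\bibitem{Mas} B. Maskit, Comparison of hyperbolic and extremal lengths, {\it Ann. Acad. Sci. Fenn.} 10 (1985).

\bibitem{McM} C. McMullen, Polynomial invariants for fibered 3-manifolds and Teichm\"uller geodesics for foliations, {\it Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

\bibitem{Min} Y. Minsky, Extremal length estimates and product regions in Teichm\"uller space, {\it Duke Math. J.} 83 (1996).

\bibitem{Mir} M. Mirzakhani, Growth of the number of simple closed geodesics on hyperbolic surfaces, {\it Ann. of Math.} 168 (2008).

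\bibitem{Miy} H. Miyachi, Extremal length functions are log-plurisubharmonic, {\it Contemp. Math.} 696 (2017).

\bibitem{Pen} R. Penner, Bounds on least dilatations, {\it Proc. Amer. Math. Soc.} 113 (1991).

\bibitem{Sul} D. Sullivan, Related aspects of positivity in Riemannian geometry, {\it J. Differential Geom.} 25 (1987).

\end{thebibliography}

\end{document}
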